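\documentclass[11pt,letterpaper]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\DontPrintSemicolon

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}

\DeclareMathOperator{\poly}{poly}
\newcommand{\eps}{\epsilon}
\newcommand{\Local}{\mbox{\tt LocalMatching}}
\newcommand{\Epoch}{\mbox{\tt Epoch}}

\title{Deterministic Round Compression for Matching and Vertex Cover\\in Strongly Sublinear Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study maximum matching and minimum vertex cover in the Massive Parallel Computation (MPC) model with $O(n^\delta)$ space per machine, for any fixed $\delta\in(0,1)$. We give a deterministic algorithm that computes a $(2+\eps)$--approximation for both problems in $O(\sqrt{\log\Delta/\log\log\Delta})$ rounds and linear total space, where $\Delta$ is the maximum degree. To our knowledge, it is the first algorithm for general graphs that takes $o(\sqrt{\log n})$ rounds. It improves the best randomized bound by a factor of $(\log\log\Delta)^{3/2}$ and the best deterministic bound quadratically.

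The algorithm replaces each vertex with an expander instead of sampling edges, and it collects neighborhoods for several future phases at once. We also prove that, under the one--versus--two cycles conjecture, approximating vertex cover takes $\Omega(\log\log\Delta)$ rounds. This bound was previously known for component--stable algorithms; ours applies to all algorithms.
\end{abstract}

\section{Introduction}

The \emph{Massive Parallel Computation} (MPC) model of Karloff, Suri, and Vassilvitskii~\cite{KSV} describes platforms in which many machines alternate between local work and a global exchange of messages. The number of rounds needed to approximate maximum matching or minimum vertex cover in an $n$--vertex graph depends strongly on the space $S$ of one machine. It is constant for $S=n^{1+\Omega(1)}$~\cite{LMSV} and $O(\log\log n)$ when $S$ is close to $n$~\cite{CLMMOS,GGKMR,ABBMS}.

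This paper concerns the regime $S=O(n^\delta)$ for a fixed $\delta\in(0,1)$. Onak~\cite{Onak} obtained a constant--factor approximation in $O(\sqrt{\log n}\,(\log\log n)^{3/2})$ rounds and $O(m)+n^{1+o(1)}$ total space, where $m$ is the number of edges. Independently, Ghaffari and Uitto~\cite{GU} obtained $O(\sqrt{\log\Delta}\,\log\log\Delta+\sqrt{\log\log n})$ rounds for maximum degree $\Delta$, and their result extends to maximal matching and maximal independent set. Both algorithms rely on random sampling.

The known deterministic algorithms are much slower. Czumaj, Davies, and Parter~\cite{CDP20} find a maximal matching in $O(\log\Delta+\log\log n)$ rounds. Simulating the distributed algorithm of Bar-Yehuda, Censor-Hillel, and Schwartzman~\cite{BCS} approximates vertex cover in $O(\log\Delta/\log\log\Delta)$ rounds. We show that the square root of this last bound suffices, with no randomness and with linear total space.

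\paragraph{Recent developments.} Ghaffari and Grunau~\cite{GG} and Mitrovi\'c, Pan, and Sheu~\cite{MPS} went well below $\sqrt{\log n}$ rounds for edge orientation and related problems that can be solved by peeling at a fixed degree threshold. Both papers list comparable progress on matching as an open problem.

\subsection{Massive Parallel Computation}

The edges of the input graph are initially spread over the machines, each of which holds $S$ words of $O(\log n)$ bits. In one round, every machine computes on its own data and then sends and receives at most $S$ words. The \emph{total space} is $S$ times the number of machines. The output is also spread over the machines.

Throughout, $\delta\in(0,1)$ and $\eps\in(0,1/4]$ are fixed, and hidden constants may depend on them. Logarithms are binary, and $\Delta\in[4,n]$ is an upper bound on the maximum degree. We assume that $n$ exceeds a sufficiently large constant, since otherwise the input fits on one machine.

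\begin{fact}[\cite{GSZ}]\label{fact:sort}
Sorting and prefix sums on $L\le\poly(n)$ words can be performed deterministically in $O(1)$ rounds, with $O(n^\delta)$ space per machine and $O(L+n^\delta)$ total space.
\end{fact}

We use the standard consequences of this fact. In $O(1)$ rounds, one can compute degrees, number the edges at every vertex, and add up values that share a key. One can also answer any batch of \emph{lookups} in a distributed table, in space linear in the size of the table and the answers.

\subsection{Maximum Matching and Minimum Vertex Cover}

We write $\nu$ for the size of a maximum matching and $\tau$ for the size of a minimum vertex cover, so $\nu\le\tau\le2\nu$. A $p$--approximation is a matching of size at least $\nu/p$ or a vertex cover of size at most $p\tau$. Our main result is the following.

\begin{theorem}\label{thm:main}
There is a deterministic MPC algorithm that computes a $(2+\eps)$--approximation to both maximum matching and minimum vertex cover in
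\[
O\left(\sqrt{\frac{\log\Delta}{\log\log\Delta}}\right)
\]
rounds, with $O(n^\delta)$ space per machine and $O(m+n)$ total space.
\end{theorem}

Additional total space helps when the degrees are moderate.

\begin{theorem}\label{thm:space}
With $O(m+n^{1+\delta})$ total space, the number of rounds in Theorem~\ref{thm:main} can be replaced by
$O\bigl(\log\Delta/\sqrt{\log n\log\log n}+\log\log\Delta\bigr)$.
\end{theorem}

Section~\ref{sec:ext} treats weighted vertex cover and $(1+\eps)$--approximate matching.

\subsection{A Lower Bound from Connectivity}

The \emph{one--versus--two cycles conjecture} states that for every constant $\delta<1$, no randomized MPC algorithm with $O(n^\delta)$ space per machine and polynomial total space distinguishes one $n$--cycle from two $(n/2)$--cycles, with high probability, in $o(\log n)$ rounds.

Ghaffari, Kuhn, and Uitto~\cite{GKU} derived from it an $\Omega(\log\log n)$ lower bound for approximating vertex cover. Their bound applies to \emph{component--stable} algorithms, whose output on a connected component does not depend on the other components. For some problems this restriction cannot be dropped~\cite{CDP21}. We show that for vertex cover it can.

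\begin{theorem}\label{thm:lower}
Let $\alpha\ge1$ be a constant and let $\Delta=\Delta(n)\le n$ tend to infinity. Suppose that a randomized MPC algorithm with $O(n^\delta)$ space per machine and polynomial total space computes, with probability at least $2/3$, an $\alpha$--approximate vertex cover of every $n$--vertex graph of maximum degree at most $\Delta$ in $o(\log\log\Delta)$ rounds. Then the one--versus--two cycles conjecture is false.
\end{theorem}

The same bound follows for maximal matching, whose endpoints form a $2$--approximate vertex cover.

\subsection{Our Techniques}

We follow the outline of~\cite{Onak,GU}. Each phase extracts a low--degree graph, collects its neighborhoods by repeatedly doubling their radius~\cite{LW}, and simulates a distributed algorithm on them. We change three things.

First, we obtain the low--degree graph by splitting every vertex into an expander, in a variant of the zig-zag product of Reingold, Vadhan, and Wigderson~\cite{RVW}. Any solution of a weighted instance on a split graph of degree $2^{O(b)}$ removes all but a $2^{-b}$ fraction of the remaining edges. We can therefore use the algorithm of~\cite{BCS} as a black box. It needs radius $O(b/\log b)$, so neighborhoods have size $2^{O(b^2/\log b)}$ and we can afford $b=\Theta(\sqrt{\log n\log\log n})$.

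Second, we avoid spending $\Theta(\log b)$ rounds per phase on doubling. We start preparing a phase $\Theta(\log b)$ phases early, with expanders strong enough to withstand the deletions that happen in the meantime. In each subsequent phase, we split this graph again, which lowers its degree, and we double the radius once. A phase then costs $O(1)$ rounds. Pipelining was used for sparse graphs by Ghaffari, Grunau, and Jin~\cite{GGJ}.

Third, since the number of edges drops geometrically, the freed space pays for larger neighborhoods in later phases. This way of keeping the total space linear appears in~\cite{ASSWZ,GG}.

The lower bound uses the graphs of Kuhn, Moscibroda, and Wattenhofer~\cite{KMW} and, like~\cite{GKU}, threads a connectivity instance through the layers of a neighborhood. Our instances are all isomorphic, so a random renaming of the vertices can take the place of component stability. Random renaming was used for this purpose by Azarmehr et al.~\cite{ABJLMZ} in a lower bound for spanning trees.

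\subsection{Comparison of the Bounds}

Under the conjecture, Theorems~\ref{thm:space} and~\ref{thm:lower} show that approximate vertex cover has round complexity $\Theta(\log\log\Delta)$ whenever $\log\Delta\le\sqrt{\log n}\,(\log\log n)^{3/2}$. One would like such a bound, or at least $\poly(\log\log n)$, for all $\Delta$. We do not achieve this, and we do not improve the bounds of~\cite{GU} for maximal matching or maximal independent set.

A better local routine is unlikely to close the gap. Azarmehr, Behnezhad, Ghafari, and Sudan~\cite{ABGS} prove that non-adaptive local computation algorithms for these problems need $D^{\Omega(\log D/\log\log D)}$ queries on graphs of degree $D$, which matches the size of our neighborhoods. Their result is not a lower bound for MPC.

\section{Degree Reduction by Splitting Vertices}\label{sec:split}

Graphs in this section and the next may have parallel edges. Apart from the expanders below, they have no loops. Edges have distinct names, which order them. We use the Margulis--Gabber--Galil expanders.

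\begin{fact}[{see~\cite[Theorem 8.2]{HLW}}]\label{fact:exp}
For every $k\ge1$, there is an $8$--regular undirected graph $X_k$ on $\mathbb Z_k^2$, with neighbors given by explicit affine maps, in which every adjacency eigenvalue other than the trivial one has absolute value at most $5\sqrt2$.
\end{fact}

Since $(5\sqrt2/8)^6<1/2$, the transition matrix $W$ of the random walk of length $6t$ on $X_k$ satisfies $\|Wf\|_2\le2^{-t}\|f\|_2$ for every $f$ with mean zero. Exactly $2^{18t}$ such walks start at each vertex, and exactly $2^{18t}$ end there.

For a graph $H$ and an integer $t\ge1$, define the \emph{split graph} $Z_t(H)$ as follows.
\begin{itemize}
\item A vertex $v$ of degree $d\ge1$ is replaced with a \emph{cloud} $C_v$, a copy of $\mathbb Z_k^2$ for $k=\lceil\sqrt d\,\rceil$. We have $d\le|C_v|\le2d$, because $k^2\le2((k-1)^2+1)$. An isolated vertex gets a cloud of one element.
\item The $i$-th edge $e$ at $v$ is assigned the $i$-th element of $C_v$ as its \emph{port} $p_v(e)$.
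\item For every edge $e=uv$ and every pair of expander walks of length $6t$, one from $p_u(e)$ in $C_u$ and one from $p_v(e)$ in $C_v$, we add an edge between the ends of the two walks.
\end{itemize}
The elements of $C_v$ are the \emph{children} of $v$, and the $2^{36t}$ edges created from $e$ are the children of $e$.

\begin{lemma}\label{lem:split}
The maximum degree of $Z_t(H)$ is at most $2^{36t}$. Moreover, let $g$ be any function from the vertices of $Z_t(H)$ to $[0,1]$. Let $\bar g(v)$ be the average of $g$ over $C_v$, and let $\tilde g(e)$ be the average of $g(z)g(z')$ over the children $zz'$ of $e$. Then
\[
\sum_{e=uv\in E(H)}\bigl|\tilde g(e)-\bar g(u)\bar g(v)\bigr|\le2^{1-t}|E(H)|.
\]
\end{lemma}

\begin{proof}
An element of a cloud is the end of $2^{18t}$ walks. Each of them starts at the port of at most one edge and is then paired with $2^{18t}$ walks in the other cloud. This proves the degree bound.

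Let $g_v$ be the restriction of $g$ to $C_v$, let $W_v$ be the transition matrix for that cloud, and put $q_v(e)=(W_vg_v)(p_v(e))\in[0,1]$. For $e=uv$ we have $\tilde g(e)=q_u(e)q_v(e)$, so
\[
|\tilde g(e)-\bar g(u)\bar g(v)|\le|q_u(e)-\bar g(u)|+|q_v(e)-\bar g(v)|.
\]
Consider a vertex $v$ of degree $d\ge1$. Its ports are distinct, and a function with values in $[0,1]$ has variance at most $1/4$. By the Cauchy--Schwarz inequality,
\[
\sum_{e\ni v}|q_v(e)-\bar g(v)|\le\sqrt d\;\|W_v(g_v-\bar g(v))\|_2\le\sqrt d\cdot2^{-t}\cdot\frac{\sqrt{2d}}{2}\le2^{-t}d.
\]
Summing over $v$ gives the claim.
\end{proof}

\paragraph{Sample application.} Let $g$ indicate the complement of a vertex cover of $Z_t(H)$. Then $\tilde g=0$, so the vertices with $\bar g(v)\le\eps$ cover all but a $2^{1-t}/\eps^2$ fraction of the edges of $H$. Because the lemma bounds a sum of absolute values, its bound also holds for any subset of the edges, even one chosen after the split graph is built. This is what allows us to build split graphs ahead of time.

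\section{Algorithm for Maximum Matching and Vertex Cover}

Given vertex capacities $c$, a \emph{fractional $c$--matching} assigns values $x_e\ge0$ to the edges so that the \emph{load} $x(v)=\sum_{e\ni v}x_e$ is at most $c(v)$ for every $v$. Its size $|x|=\sum_ex_e$ is at most the total capacity of any vertex cover. A vertex is \emph{$\eta$--tight} if $x(v)\ge(1-\eta)c(v)$. We fix $\eta=\eps/4$.

The \emph{view} $B_\rho(z)$ is the set of edges that lie on walks of length at most $\rho$ starting at $z$. It has at most $2D^\rho$ edges if the maximum degree is at most $D\ge2$.

\subsection{Review of a Distributed Algorithm}

Algorithm~\ref{alg:local} is a version of the algorithm of Bar-Yehuda, Censor-Hillel, and Schwartzman~\cite{BCS} with integer arithmetic. We include its analysis for completeness.

\begin{algorithm}[ht]
\caption{$\Local(H,c,D)$}\label{alg:local}
$y\leftarrow0$, \ $K\leftarrow\sqrt{\log D}$, \ $I\leftarrow\lfloor4K/\eta+\log_KD\rfloor+1$, \ $h(z)\leftarrow\lfloor\eta c(z)\rfloor$ for all $z$\;
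\For{$I$ {\rm iterations}}{
Call $z$ active if $y(z)<c(z)-h(z)$, and call an edge active if both its endpoints are\;
Every $z$ with $d\ge1$ active edges requests $\lfloor h(z)/d\rfloor$ along each of them\;
Every active $z$ goes through the requests it received, in the order of edge names, and grants as much of each as it can without granting more than $c(z)-h(z)-y(z)$ in total\;
Increase every $y_e$ by the amounts granted along $e$ in both directions\;
}
\Return{$y$}
\end{algorithm}

\begin{lemma}\label{lem:local}
Let $H$ have maximum degree at most $D$, where $D\ge16$, and let every non-isolated vertex have an integer capacity $c(z)\ge D/\eta$. Then \Local{} returns an integer--valued fractional $c$--matching in which every edge has an $\eta$--tight endpoint. The values on the edges at $z$ are determined by $B_R(z)$ and the capacities of its vertices, where $R=3I+1=O(\log D/\log\log D)$.
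\end{lemma}

\begin{proof}
In one iteration, the amounts granted by an active vertex $z$ raise its load to at most $c(z)-h(z)$, and its own requests add at most $h(z)$. Capacities are therefore respected. A vertex that fails to grant a request in full becomes inactive, and inactive vertices are $\eta$--tight.

Suppose that $z$ has $d\ge1$ active edges in some iteration. Since $h(z)\ge D$, each of its requests is at least $h(z)/(2d)\ge\eta c(z)/(4d)$. If at least $d/K$ requests are granted in full, the load of $z$ grows by at least $\eta c(z)/(4K)$. This happens at most $4K/\eta$ times. Otherwise, fewer than $d/K$ of its edges remain active, and this happens at most $\log_KD+1$ times. Hence no edge is active after $I$ iterations. The bound on $R$ holds because an iteration takes three rounds of communication between neighbors.
\end{proof}

\subsection{The MPC Algorithm}

Let $G=(V,E)$ be the input graph, with positive integer weights $w(v)\le\poly(n)$. After multiplying the weights by $n^4$, we may assume that $w(v)\ge n^4$. We maintain an integer--valued fractional $w$--matching $x$, which starts at zero and only grows. A vertex is \emph{alive} if it is not $\eps$--tight, and an edge is alive if both its endpoints are. Our goal is to leave few edges alive.

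The computation consists of \emph{epochs}. An epoch with integer parameters $b\ge2$ and $T\ge1$ has $T$ \emph{phases}, each intended to divide the number of alive edges by $2^b$.

\paragraph{Parameters.} Let $R=O(b/\log b)$ be the radius in Lemma~\ref{lem:local} for $D=2^{72b}$, and let $A=\lceil\log R\rceil$. For $0\le a\le A$, set
\[
t_a=(a+2)b,\qquad D_a=2^{36t_a},\qquad N_a=D_aD_{a+1}\cdots D_A,
\]
and let $N_{A+1}=1$. In particular, $D_0=2^{72b}$. Since $(a+2)2^{-a}\le2$, we have $2^{A-a}\log D_a\le144bR$. Also $\log N_0=O(bA^2)$ and $A=O(\log b)$. Consequently, there is a constant $\kappa$ such that $P=P(b)=2^{\kappa b^2/\log b}$ satisfies
\begin{equation}\label{eq:P}
2^{A+1}N_0\le P\qquad\text{and}\qquad 2D_a^{2^{A-a}}\le P\quad\text{for }0\le a\le A.
\end{equation}
Fix a constant $b_0\ge2$ such that $2^b\ge8(A+1)/\eps^2$ for all $b\ge b_0$.

\paragraph{The graphs used in a phase.} Let $G_j$ be the graph of edges alive at the start of phase $j$, with $G_j=G_1$ for $j<1$ and with $G_{T+1}$ describing the end of the epoch. If $H$ arises from $G$ by splitting and deleting edges, then each of its vertices and edges has an \emph{ancestor} in $G$. We write $H|G_j$ for the graph that keeps all vertices of $H$ and the edges whose ancestors lie in $G_j$. For phase $i$, define
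\[
H_i^{A+1}=G,\qquad H_i^a=Z_{t_a}\bigl(H_i^{a+1}|G_{i-a}\bigr)\quad\text{for }a=A,\ldots,0.
\]
Thus $H_i^a$ has maximum degree at most $D_a$ and can be built $a$ phases before phase $i$. Since the graphs $G_j$ are nested, every edge of $G_{i-a}$ has exactly $N_{a+1}$ descendants in $H_i^{a+1}$ and exactly $N_a$ descendants in $H_i^a$.

\begin{algorithm}[ht]
\caption{$\Epoch(b,T)$}\label{alg:epoch}
\For{$j=1-A,\ldots,T$}{
\ForEach{\rm $a\in\{0,\ldots,A\}$ with $1\le j+a\le T$, in parallel,}{
Build $H_{j+a}^a$ from $H_{j+a}^{a+1}$ and $G_j$\label{line:build}\;
Collect $B_{2^{A-a}}(z)$ for every non-isolated vertex $z$ of $H_{j+a}^a$\label{line:views}\;
}
\If{$j\ge1$}{
Set $\gamma(v)=w(v)-x(v)$ for $v\in V$, and pass $\gamma$ down through $H_j^A,\ldots,H_j^0$ by dividing the value of each vertex equally among its children\label{line:cap}\;
$y\leftarrow\Local(H_j^0,\lfloor\gamma\rfloor,D_0)$\label{line:sim}\;
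Increase every $x_e$ by the sum of $y$ over the descendants of $e$\label{line:update}\;
}
}
\end{algorithm}

Algorithm~\ref{alg:epoch} describes an epoch. Lines~\ref{line:cap}--\ref{line:update} are phase $j$.

\begin{lemma}\label{lem:progress}
Let $b\ge b_0$ and $P^4\le n^\delta$. If at most $M$ edges are alive before $\Epoch(b,T)$, then afterwards $x$ is still a fractional $w$--matching and at most $M2^{-bT}$ edges are alive.
\end{lemma}

\begin{proof}
We prove by induction that $|E(G_j)|\le M2^{-(j-1)b}$ for all $j\le T+1$. This holds for $j\le1$. Assume it for all $j\le i$, consider phase $i$, and write $H^a$ for $H_i^a$.

A non-isolated vertex $z$ of $H^0$ descends from an alive vertex. The clouds along its line of descent have sizes at most $2n,2D_A,\ldots,2D_1$. By~\eqref{eq:P} and $P\le n$,
\[
\gamma(z)\ge\frac{\eps n^4}{2nP}\ge\frac{D_0}{\eta}+1 .
\]
Hence Lemma~\ref{lem:local} applies, and $\lfloor\gamma(z)\rfloor\ge(1-\eta)\gamma(z)$. The values $\gamma(z)$ of the descendants of $v\in V$ in $H^0$ add up to $\gamma(v)$, so Line~\ref{line:update} respects the capacities $w$.

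Let $g_0(z)=0$ if $z$ is non-isolated in $H^0$ and $\eta$--tight for $y$, and let $g_0(z)=1$ otherwise. Define $g_{a+1}$ on the vertices of $H^{a+1}$ by averaging $g_a$ over children, and put $g=g_{A+1}$. Every vertex $z$ of $H^0$ satisfies $y(z)\ge(1-2\eta)(1-g_0(z))\gamma(z)$. Summing over the descendants of $v\in V$, we see that the load of $v$ grows by at least $(1-2\eta)(1-g(v))\gamma(v)$. Its unused capacity after the phase is therefore at most $(g(v)+2\eta)w(v)$. As $2\eta=\eps/2$,
\begin{equation}\label{eq:alive}
g(v)>\eps/2\quad\text{for every vertex $v$ that remains alive.}
\end{equation}

For $0\le a\le A+1$, define
\[
\Phi_a=\frac1{N_a}\sum_{zz'\in E(H^a|G_i)}g_a(z)g_a(z').
\]
Lemma~\ref{lem:local} gives $\Phi_0=0$. The edges of $H^a|G_i$ are exactly the children of the edges of $H^{a+1}|G_i$. In the notation of Lemma~\ref{lem:split}, this means that
\[
\Phi_a=\frac1{N_{a+1}}\sum_{e\in E(H^{a+1}|G_i)}\tilde g_a(e).
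\]
Apply that lemma to $H^{a+1}|G_{i-a}$, which contains $H^{a+1}|G_i$ and has $N_{a+1}|E(G_{i-a})|$ edges. Together with the induction hypothesis, it yields
\[
\Phi_{a+1}-\Phi_a\le2^{1-t_a}|E(G_{i-a})|\le2^{1-(a+2)b}\cdot M2^{-(i-a-1)b}=2M2^{-(i+1)b}.
\]
Thus $\Phi_{A+1}=\sum_{uv\in E(G_i)}g(u)g(v)\le2(A+1)M2^{-(i+1)b}$. By~\eqref{eq:alive}, every edge of $G_{i+1}$ contributes more than $\eps^2/4$ to this sum. We conclude that
\[
|E(G_{i+1})|\le\frac{8(A+1)}{\eps^22^b}\cdot M2^{-ib}\le M2^{-ib}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:impl}
Under the assumptions of Lemma~\ref{lem:progress}, $\Epoch(b,T)$ can be executed deterministically in $O(T+\log b)$ rounds, with $O(n^\delta)$ space per machine and $O(m+n+MP^4)$ total space.
\end{lemma}

\begin{proof}
The outer loop has $T+A$ iterations, and we implement each in $O(1)$ rounds. For a split graph, we store only its edges and its non-isolated vertices. By~\eqref{eq:P}, there are $O(MP)$ of them, and each view has at most $P$ edges. A vertex or edge is named by its ancestor and the choices of children that lead to it, which takes $O(\log n)$ bits. Each vertex also stores the product of the cloud sizes along its line of descent.

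In Line~\ref{line:build}, the graph $H_{j+a}^{a+1}$ is either $G$ or was built in the previous iteration. Its edges look up whether their ancestors are alive. We compute the degrees and ports in the surviving graph by sorting. Each surviving edge then generates its $D_a\le P$ children locally.

In Line~\ref{line:views} with $a=A$, a view is a list of incident edges and is obtained by sorting. For $a<A$, let $\rho=2^{A-a-1}$. The view of radius $\rho$ of the parent of $z$ in $H_{j+a}^{a+1}$ was collected in the previous iteration. Passing to parents maps walks to walks of the same length. So every edge of $B_\rho(z)$ is a child of an edge in the parent's view. The machine responsible for $z$ looks up that view and the at most $P^2$ children of its edges, and extracts $B_\rho(z)$. It then looks up $B_\rho(z')$ for each of the at most $P+1$ vertices $z'$ of $B_\rho(z)$. The union of these views is $B_{2\rho}(z)$.

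For Lines~\ref{line:cap} and~\ref{line:sim}, each vertex of $H_j^0$ computes its capacity from the unused capacity of its ancestor and then looks up the capacities in its view. The view has radius $2^A\ge R$, so the vertex can compute $y$ on its edges locally. Line~\ref{line:update}, the new loads, and the new set of alive edges require only sums and lookups.

Each stored vertex needs $O(P^2)=O(n^\delta)$ words. We keep $O(A+1)=O(P)$ split graphs at any time, so they take $O(MP^4)$ words in total.
\end{proof}

We now chain epochs together to obtain the general form of our result.

\begin{theorem}\label{thm:full}
Let $4\le\Lambda\le\poly(n)$. With $O(n^\delta)$ space per machine, one can deterministically compute a fractional $w$--matching in which at most $m/\Lambda$ edges have no $\eps$--tight endpoint, using either
\begin{enumerate}
\item[(a)] $O(\sqrt{\log\Lambda/\log\log\Lambda})$ rounds and $O(m+n)$ total space, or
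\item[(b)] $O(\log\Lambda/\sqrt{\log n\log\log n}+\log\log\Lambda)$ rounds and $O(mn^\delta+n)$ total space.
\end{enumerate}
\end{theorem}

\begin{proof}
For $s\ge2$, let $b(s)$ be the largest integer $b\ge b_0$ with $P(b)^4\le2^s$, or $b_0$ if there is none. Then $b(s)=\Theta(\sqrt{s\log s})$ and $P(b(s))^4=O(2^s)$.

For (a), first run $\Epoch(b_0,1)$. This takes $O(1)$ rounds and linear space, and leaves at most $m/4$ edges alive. Next, for $\sigma=2,4,8,\ldots$ with $\sigma<\log\Lambda$, run $\Epoch(b,\lceil\sigma/b\rceil)$ with $b=b(\min\{\sigma,\delta\log n\})$. By Lemma~\ref{lem:progress} and induction, at most $m2^{-\sigma}$ edges are alive before this epoch and at most $m2^{-2\sigma}$ after it. Its total space is $O(m+n+m2^{-\sigma}\cdot2^\sigma)=O(m+n)$.

Since $\sigma=O(\log n)$, we have $b=\Theta(\sqrt{\sigma\log\sigma})$. The epoch therefore takes $O(\sigma/b+\log b)=O(\sqrt{\sigma/\log\sigma})$ rounds. These bounds grow geometrically, and their sum is $O(\sqrt{\log\Lambda/\log\log\Lambda})$.

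For (b), run one epoch with $b=\min\{b(\delta\log n),\,b_0+\lceil\log\Lambda\rceil\}$ and $T=\lceil(\log\Lambda)/b\rceil$.
\end{proof}

\subsection{Rounding}

It remains to turn a fractional matching into a matching. We use pairwise independence and the method of conditional expectations, as in~\cite{CPS,CDP20}. We process one digit of the values at a time, so that high--degree vertices need not fit on a machine.

\begin{lemma}\label{lem:round}
Given a fractional matching $x$ in $G$ for unit capacities, one can deterministically find a matching of size $\Omega(|x|-1/n)$ in $O(1)$ rounds, with $O(n^\delta)$ space per machine and $O(m+n)$ total space.
\end{lemma}

\begin{proof}
Let $L$ be the largest power of two not exceeding $n^\delta$, and choose $q=O(1)$ with $L^q\ge n^3$. Rounding all values down to multiples of $L^{-q}$ loses at most $1/n$. We show how to pass from multiples of $L^{-j}$ to multiples of $L^{-(j-1)}$ while losing a factor of at most $16$. Doing this for $j=q,\ldots,1$ proves the lemma.

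Write $L^{j-1}x_e=a_e+f_e$, where $a_e$ is an integer and $f_e\in\{0,1/L,\ldots,(L-1)/L\}$. At each vertex $v$, list the edges with $f_e>0$. Put an edge in group $\lfloor s\rfloor$ of $v$, where $s$ is the sum of $f$ over the preceding edges. Each group has at most $L$ edges and total value less than $2$, and $v$ has at most $\lceil\sum_{e\ni v}f_e\rceil$ groups.

We will find a set $F$ of at least $\sum_ef_e/16$ listed edges with at most one edge in each group. We then replace $x_e$ by $(a_e+1)/L^{j-1}$ for $e\in F$ and by $a_e/L^{j-1}$ otherwise. The new load of $v$ is at most $\lceil L^{j-1}x(v)\rceil/L^{j-1}\le1$, and the new size is at least $|x|/16$.

Mark each listed edge with probability $f_e/8$, pairwise independently, and let $Y_e$ indicate that $e$ is marked. A random affine function over a field of size $2^\ell\ge\max\{m,8L\}$ provides such marks from a seed of $2\ell=O(\log n)$ bits. Let $F$ consist of the marked edges that share no group with another marked edge. Then
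\[
|F|\ge\Psi:=\sum_eY_e-\sum_{\text{groups }U}\ \sum_{e\in U}\ \sum_{e'\in U\setminus\{e\}}Y_eY_{e'} .
\]
Each edge lies in two groups, so $\mathbb E[\Psi]\ge\sum_e(f_e/8)(1-4/8)=\sum_ef_e/16$.

Store each group on one machine, using $O((m+n)/n^\delta)$ machines, and fix the seed $\log L$ bits at a time. For each of the $L$ choices of the next bits, every machine computes the conditional expectation of its terms of $\Psi$ by enumerating the remaining bits. We add up these numbers and keep the best choice. After $O(1)$ such steps, the seed is fixed and $\Psi$ is at least its initial expectation.
\end{proof}

\begin{corollary}[Restatement of Theorems~\ref{thm:main} and~\ref{thm:space}]
With $O(n^\delta)$ space per machine, a $(2+\eps)$--approximation to maximum matching and to minimum vertex cover can be computed deterministically in $O(\sqrt{\log\Delta/\log\log\Delta})$ rounds and $O(m+n)$ total space, or in $O(\log\Delta/\sqrt{\log n\log\log n}+\log\log\Delta)$ rounds and $O(m+n^{1+\delta})$ total space.
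\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:full}(a) with unit weights and $\Lambda=\Delta/\eps$. Since $\tau\ge m/\Delta$, at most $\eps\tau$ edges remain alive. The $\eps$--tight vertices, together with one endpoint of each alive edge, form a vertex cover $C$ with
\[
|C|\le\frac{2|x|}{1-\eps}+\eps\tau\le\Bigl(\frac2{1-\eps}+\eps\Bigr)\tau .
\]

The first inequality, with $\nu\le|C|$, $\tau\le2\nu$, and $\eps\le1/4$, also gives $|x|\ge3\nu/16$. Lemma~\ref{lem:round} therefore yields a matching of size at least $\theta\nu$ for a constant $\theta>0$. Repeat this $\lceil1/(\theta\eps)\rceil$ times, each time on the graph induced by the unmatched vertices, and let $F$ be the union of the matchings found. The remaining graph has no matching larger than $\eps\nu$. Indeed, otherwise every repetition would have added more than $\theta\eps\nu$ edges, giving $|F|>\nu$. Hence $\nu\le2|F|+\eps\nu$. Rescaling $\eps$ proves the first claim.

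For the second claim, if $\Delta\ge n^{\delta/2}$, the two round bounds agree up to a constant factor. Otherwise $m\le n^{1+\delta/2}$, and we use Theorem~\ref{thm:full}(b) with $\delta/2$ in place of $\delta$.
\end{proof}

\subsection{Extensions}\label{sec:ext}

Both of the following algorithms are deterministic and use $O(\sqrt{\log n/\log\log n})$ rounds, $O(n^\delta)$ space per machine, and $O(m+n)$ total space.

\begin{description}
\item[Weighted vertex cover:] For positive integer weights bounded by $\poly(n)$, apply Theorem~\ref{thm:full}(a) with $\Lambda=m+4$. No edge remains alive, so the $\eps$--tight vertices form a cover. Its weight is at most $2|x|/(1-\eps)$, which is at most $2/(1-\eps)$ times the optimum.

\item[$(1+\eps)$--approximate matching:] Fischer, Mitrovi\'c, and Uitto~\cite{FMU} give a deterministic reduction of this problem to $\poly(1/\eps)$ steps, using $\poly(1/\eps)$ words per vertex. Each step either computes a constant--factor approximate matching or processes disjoint connected subgraphs of size $\poly(1/\eps)$. Theorem~\ref{thm:main} handles steps of the first kind and Fact~\ref{fact:sort} those of the second.
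\end{description}

\section{Lower Bound without Component Stability}

In this section, we prove Theorem~\ref{thm:lower}. We need the following properties of the graphs of Kuhn, Moscibroda, and Wattenhofer.

\begin{fact}[\cite{KMW}; see also~\cite{CL}]\label{fact:kmw}
For all integers $k\ge1$ and $\beta\ge2(k+1)$, there is a graph $\Gamma$ on $\beta^{O(k^2)}$ vertices, with disjoint nonempty vertex sets $U_0$ and $U_1$, such that:
\begin{enumerate}
\item $U_0$ is independent, and at most $2(k+1)|U_0|/\beta$ vertices lie outside it;
\item every vertex of $U_0$ has exactly one neighbor in $U_1$;
\item for all $u\in U_0$ and $v\in U_1$, the views $B_k(u)$ and $B_k(v)$ are isomorphic as trees rooted at $u$ and $v$.
\end{enumerate}
\end{fact}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Suppose that the algorithm takes $r=o(\log\log\Delta)$ rounds. We first use it to compose many permutations of $[N]=\{1,\ldots,N\}$ in $O(r+1)$ rounds, and then use this to count cycles.

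Fix $\xi>0$ with $(1+\xi)\delta<1$, and let $n=\lceil N^{1+\xi}\rceil$. Machines of size $O(n^\delta)$ are then strongly sublinear in $N$. Let $\Gamma$ be the graph from Fact~\ref{fact:kmw} for $k=\lfloor(\log\Delta(n))^{1/3}\rfloor$ and $\beta=\lceil12\alpha\rceil(k+1)$. It has $\Delta^{o(1)}$ vertices, so it can be constructed on one machine. Let $\Gamma^*$ consist of $N$ disjoint copies of $\Gamma$, padded with isolated vertices to $n$ vertices. It has maximum degree at most $\Delta$ and a vertex cover of size at most $N|U_0|/(6\alpha)$.

\medskip\noindent\emph{Making the algorithm symmetric.} Before running the algorithm, rename the vertices by a uniformly random permutation and sort the edges. The permutation is obtained by sorting random keys, and we add the polynomially small probability of a tie to the final error. If the output has more than $N|U_0|/6$ vertices, replace it by the empty set.

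On any graph isomorphic to $\Gamma^*$, a vertex that plays the role of $z\in V(\Gamma)$ is now selected with a probability $\phi(z)$ that depends only on $z$. Let $u$ be uniform in $U_0$ and let $v$ be its neighbor in $U_1$. The size limit gives $\mathbb E[\phi(u)]\le1/6$. The output is a vertex cover with probability at least $2/3$, so $\phi(u)+\phi(v)\ge2/3$. Hence $\mathbb E[\phi(v)]\ge1/2$.

\medskip\noindent\emph{Composing permutations.} Let $\pi_1,\ldots,\pi_k$ be permutations of $[N]$, and let $f\colon[N]\to\{0,1\}$. Choose $u$ and $v$ as above, and let $B$ be their common view, a tree with root $o$. Build the following graph, and pad it to $n$ vertices.
\begin{itemize}
\item For each $y\in[N]$, take a copy $\Gamma_y$ of $\Gamma$. Identify $B$ with $B_k(u)$ if $f(y)=0$ and with $B_k(v)$ if $f(y)=1$. Delete the vertices of $B$ of depth less than $k$, and name each vertex $z$ of depth $k$ by $(z,y)$.
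\item Add a vertex $(z,x)$ for every $z\in B$ of depth less than $k$ and every $x\in[N]$.
\item For every edge of $B$ from $z$ at depth $j-1$ to $z'$ at depth $j$, and every $x\in[N]$, join $(z,x)$ to $(z',\pi_j(x))$.
\end{itemize}
Each edge depends on at most one entry of the input, so the construction takes $O(1)$ rounds.

Fix $x$ and let $y=\pi_k\cdots\pi_1(x)$. The vertices $(z,\pi_j\cdots\pi_1(x))$, where $z$ has depth $j$ and $0\le j\le k$, form a copy of $B$ that restores the deleted part of $\Gamma_y$. The whole graph is therefore isomorphic to $\Gamma^*$. The vertex $(o,x)$ plays the role of $u$ if $f(y)=0$ and the role of $v$ if $f(y)=1$. It is selected with probability at most $1/6$ in the first case and at least $1/2$ in the second.

By the Chernoff bound, $O(\log N)$ independent parallel repetitions determine $f(\pi_k\cdots\pi_1(x))$ for all $x$ with high probability. Letting $f$ range in parallel over the bits of its argument, we obtain $\pi_k\cdots\pi_1$ in $O(r+1)$ rounds and polynomial total space. In particular, from one permutation we can compute all its powers up to the $k$-th within these bounds.

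\medskip\noindent\emph{Counting cycles.} Given a union of cycles, let $[N]$ index its edges taken in both directions. Let $\pi$ map each directed edge to the next one along its cycle. Every cycle contributes two orbits of $\pi$. We maintain $\pi^{k^i}$ and the function $\mu_i(x)=\min\{\pi^j(x):0\le j<k^i\}$, using
\[
\mu_{i+1}(x)=\min_{0\le j<k}\mu_i\bigl(\pi^{jk^i}(x)\bigr).
\]
Each step takes $O(r+1)$ rounds. After $i=\lceil\log_kN\rceil$ steps, the number of orbits equals the number of $x$ with $\mu_i(x)=x$. Since $\log k=\Theta(\log\log\Delta)$, the total number of rounds is $O((r+1)\log N/\log k)=o(\log N)$, which contradicts the conjecture.
\end{proof}

\end{document}
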